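\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bXi}{\boldsymbol{\Xi}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\KL}{KL}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\noindent
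{\bf\large Markov processes commuting with a flow and the quasi-similarity of Kolmogorov systems}

\vspace{8mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\small{\bf Abstract.}
We prove that any two Kolmogorov automorphisms are quasi-similar in the sense of Vershik: their Koopman operators are intertwined by an injective Markov operator with dense range. In particular, the quasi-similarity class of the Bernoulli shifts has non-Bernoulli members. This answers a question of Ryzhikov and Thouvenot, and the answer carries over to every countable group with an element of infinite order. More generally, an ergodic system of positive entropy is quasi-similar to the product of its Pinsker factor with a Bernoulli system, so two such systems are quasi-similar exactly when their Pinsker factors are. This holds for flows and for free actions of countably infinite amenable groups. The proof runs a Markov process which commutes with the dynamics and measures how far the associated filter is from being multiplicative. As an application, all Kolmogorov flows are intertwined with one and the same Ornstein--Uhlenbeck process driven by a shift.}

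\section{Introduction}

A measure preserving transformation or flow $\Phi$ acts on square integrable functions through the operators $S_tf=f\circ\Phi_t$. Two systems are isomorphic when these operators are conjugate by an invertible Markov operator which is multiplicative. If multiplicativity is dropped, and the intertwining Markov operator is only asked to be injective with dense range, one obtains the {\it quasi-similarity} of Vershik \cite{Ve05}, written here $\sim$. It is an equivalence relation which lies between isomorphism and unitary equivalence.

Vershik asked whether quasi-similar automorphisms must be isomorphic, with emphasis on Kolmogorov automorphisms ($K$-automorphisms) and on the invariance of entropy. Fr\k{a}czek and Lema\'nczyk \cite{FrLe10} found two ergodic automorphisms which are quasi-similar without being weakly isomorphic. Ryzhikov and Thouvenot \cite{RyTh24} then proved that all Bernoulli actions of a countably infinite group are quasi-similar, whatever their entropies. They left open whether this class contains an action which is not Bernoulli. To our knowledge theirs is the strongest earlier result on the problem.

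We determine the class completely for automorphisms, for flows, and for free actions of countably infinite amenable groups: it consists of all the $K$-systems. This is a special case of the relation
\begin{equation}\label{eq1.1}
\bX\ \sim\ \bZ\times\bW ,
\end{equation}
which we prove for every free ergodic system $\bX$ of positive entropy. Here $\bZ$ is the Pinsker factor of $\bX$ and $\bW$ is the shift of a white noise. Pinsker conjectured that every ergodic automorphism is the product of a zero entropy automorphism and a $K$-automorphism. Ornstein \cite{Or73b} disproved this, and Austin \cite{Au18} showed that one can split off a Bernoulli factor with a complement of arbitrarily small entropy. Relation \eqref{eq1.1} says that Pinsker's original statement is true up to quasi-similarity. We do not use Austin's theorem.

The approach resembles the work of Beznea, Bezzarga, and C\^{\i}mpean \cite{BBC24}, with which it shares two ideas. The first is to pair a flow with a Markov process that commutes with it; their main example is a measure-valued process without spatial motion. The second is to recognize deterministic behaviour by the multiplicativity of Markov operators. We observe a function $g$ along the whole orbit, through a noise whose effect diminishes in an auxiliary time $r$. This Markov evolution commutes with $\Phi$, and so do the conditional expectations $\pi_r$ given the observations. The defect of multiplicativity $\pi_r(g^2)-(\pi_rg)^2$ turns out to measure the correlation of $g$ with a Bernoulli system. When the defect vanishes, $g$ generates a factor of zero entropy.

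Several tools are borrowed. The Bernoulli system just mentioned is the innovation process of filtering theory \cite{FKK72}. The observation scheme is a form of Eldan's stochastic localization \cite{El13}; an equivariant version was used by Nam, Sly, and Zhang \cite{NSZ22} to construct factors of i.i.d.\ processes on trees. The link between filtering error and information is due to Duncan \cite{Du70}, and the link between perfect filtering and disjointness to Furstenberg \cite{Fu67}. Convex combinations of intertwining operators were used to obtain quasi-similarity in \cite{FrLe10}.

The paper is arranged in the following way.

Section \ref{sec2} fixes the notation and states the facts we need about Bernoulli systems and white noise.

The commuting Markov process is studied in Section \ref{sec3}. Theorem \ref{thm3.2} identifies the orthogonal complement of the Pinsker factor with the space spanned by the Markov images of the white noise.

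Relation \eqref{eq1.1} is Theorem \ref{thm4.1}, the main result. It is followed in Subsection \ref{subsec4.1} by the classification of the systems of positive entropy (Corollary \ref{cor4.4}) and of the $K$-systems (Corollary \ref{cor4.5}). The question from \cite{RyTh24} is answered in Subsection \ref{subsec4.2}, for all countable groups which are not torsion groups.

Section \ref{sec5} contains the application to the intrinsically random flows of Misra, Prigogine, and Courbage. The proofs of three lemmas are placed in the Appendix.

\section{Measure preserving systems and Markov intertwiners}\label{sec2}

\paragraph{Systems and intertwiners.}
Except in Subsection \ref{subsec4.2}, $G$ is either a countably infinite amenable group or $\R$. We write it multiplicatively, with unit $e$, and $m$ is the counting measure or the Lebesgue measure. A {\it system} $\bX=(E,\mu,\Phi)$ is a standard probability space with a jointly measurable, measure preserving action of $G$. We act on the right, $\Phi_{st}=\Phi_t\circ\Phi_s$, so that $S_tf:=f\circ\Phi_t$ is a strongly continuous representation of $G$ on the real space $L^2(\bX):=L^2(E,\mu)$. The letters $\Phi$ and $S$ are used for all systems, and factors are identified with invariant sub-$\sigma$-algebras. A system is {\it free} if almost every point has trivial stabilizer.

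A bounded operator $J:L^2(\bX')\to L^2(\bX)$ is {\it Markov} if it preserves positivity, $J1=1$, and $J^*1=1$. It is then a contraction, and $|Jf|^p\leqslant J(|f|^p)$ for bounded $f$ and $p\geqslant1$. An {\it intertwiner from $\bX'$ to $\bX$} is a Markov operator such that $JS_t=S_tJ$ for all $t\in G$. Adjoints, products, convex combinations, and norm limits of intertwiners are intertwiners. The intertwiners are exactly the operators $Jf=\Ee_\lambda[f\,|\,\bX]$, where $\lambda$ is a joining of $\bX$ and $\bX'$.

We call $\bX$ and $\bX'$ {\it quasi-similar}, and write $\bX\sim\bX'$, if some intertwiner between them is injective and has dense range. Equivalently, the intertwiner and its adjoint both have dense range. This property is preserved by adjoints and products, so $\sim$ is an equivalence relation.

\paragraph{Entropy and Bernoulli systems.}
Put $G_0:=G$ if $G$ is countable and $G_0:=\Z$ if $G=\R$. Fix finite sets $F_n\subset G_0$ with $|F_nt\,\triangle\,F_n|/|F_n|\to0$ for all $t\in G_0$, taking $F_n=\{1,\dots,n\}$ if $G=\R$. In both cases
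\begin{equation}\label{eq2.1}
\limsup_n\, m(F_nK)/|F_n|\leqslant1\quad\mbox{for every compact } K\subset G.
\end{equation}
For a finite partition $\cP$ let $\cP^F:=\bigvee_{t\in F}\Phi_t^{-1}\cP$ and $h(\cP):=\lim_nH(\cP^{F_n})/|F_n|$. The entropy of the system is $h(\bX):=\sup_\cP h(\cP)$. The sets $A$ with $h(\{A,A^c\})=0$ form the {\it Pinsker $\sigma$-algebra} $\Pi=\Pi(\bX)$, which is the largest factor of zero entropy.

A nontrivial system with trivial $\Pi$ is called a {\it $K$-system}; it is ergodic and has positive entropy. For $G=\Z$ and $G=\R$ these are the usual $K$-automorphisms and $K$-flows. For these two groups every ergodic system of positive entropy is free.

For countable $G$, a {\it Bernoulli system} is one isomorphic to the shift of a nontrivial i.i.d.\ family indexed by $G$. A flow is Bernoulli if every $\Phi_t$, $t\neq0$, is a Bernoulli automorphism. Infinite entropy is allowed. A product of two Bernoulli systems is Bernoulli, and the entropies add. We use the following classical results.
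\begin{enumerate}
\item[(B1)] If $\bX$ is free and ergodic, then every Bernoulli system $\bB$ with $h(\bB)<h(\bX)$ is a factor of $\bX$. This is Sinai's theorem; see \cite{Or74} and \cite{OrWe87} for flows and amenable groups.
\item[(B2)] The product measure is the only joining of a Bernoulli system with a system of zero entropy; see \cite{Fu67} and \cite{GTW00}. For flows, apply this to the time-one maps.
\item[(B3)] For $G=\Z$ or $\R$, a nontrivial factor of a Bernoulli system is Bernoulli. The special flow over the $(\frac12,\frac12)$-shift, under a roof which depends only on the zero coordinate and takes two values with irrational ratio, is Bernoulli; see \cite{Or70} and \cite{Or74}.
\end{enumerate}

\paragraph{White noise.}
Let $(W(\zeta))$, $\zeta\in L^2(G\times\R_+)$, be an isonormal Gaussian process which generates the $\sigma$-algebra of its probability space. Put $\tau_t\zeta(u,r):=\zeta(t^{-1}u,r)$, and use the same symbol for the translation of functions on $G$. The {\it white noise system} $\bW$ is given by $S_tW(\zeta)=W(\tau_t\zeta)$. It is a Bernoulli system. The variables
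$$
W_r(\varphi):=W(\varphi\otimes1_{[0,r]}),\qquad r\geqslant0,\ \varphi\in C_c(G),
$$
generate its $\sigma$-algebra. For countable $G$ we simply have one Brownian motion at each site of $G$. We denote by $\Ee_n$ the conditional expectation given $\sigma(W_r(\varphi):r\leqslant n,\ \varphi\in C_c(G))$.

For a contraction $A$ of $L^2(G\times\R_+)$ let $\Gamma(A)$ be its second quantization, which acts as $A^{\otimes k}$ on the $k$-th Wiener chaos. It is a Markov operator on $L^2(\bW)$ and $\Gamma(A)\Gamma(A')=\Gamma(AA')$. We have $S_t=\Gamma(\tau_t)$ and $\Ee_n=\Gamma(1_{G\times[0,n]})$, where a function stands for the corresponding multiplication operator. We fix
$$
\rho:=1/\sqrt2,\qquad T:=\Gamma(\rho).
$$
The Ornstein--Uhlenbeck operator $T$ is self-adjoint and injective, and it commutes with every $S_t$. Nelson's hypercontractivity theorem gives
\begin{equation}\label{eq2.2}
\|Tf\|_2\leqslant\|f\|_{3/2},\qquad f\in L^2(\bW).
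\end{equation}
For these facts see \cite{Ja97}, Chapters 4 and 5.

The next two lemmas are proved in Appendix (A.1) and (A.2).

\begin{lem}\label{lem2.1}
Let $\bZ$ be the Pinsker factor of $\bX$. For every intertwiner $J$ from $\bW$ to $\bX$ there is a unique intertwiner $\widetilde J$ from $\bZ\times\bW$ to $\bX$ such that
$$
\widetilde J(a\otimes f)=a\,Jf\quad\mbox{for all } a\in L^\infty(\Pi),\ f\in L^2(\bW).
$$
\end{lem}

A {\it configuration} is a function $\sigma:G\to\{-1,0,1\}$ with locally finite support. The group acts by $(\Phi_u\sigma)(t):=\sigma(ut)$, and locally finite sets are identified with their indicator functions.

\begin{lem}\label{lem2.2}
Let $K\subset G$ be compact and nonempty, and let $\varepsilon>0$. There is a stationary, locally finite random set $\xi\subset G$, of positive and finite intensity, with the following properties.
\begin{enumerate}
\item[(i)] The sets $tK$, $t\in\xi$, are pairwise disjoint.
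\item[(ii)] Let $\bD$ be the system of configurations obtained by placing independent fair signs at the points of $\xi$. Then $\bD$ is a factor of a Bernoulli system of entropy less than $\varepsilon$.
\end{enumerate}
\end{lem}

\section{A Markov process commuting with the flow}\label{sec3}

In this section $\bX$ is an arbitrary system. Let $g\in L^2(\bX)$ and put
$$
g_\varphi:=\int_G\varphi(t)\,S_tg\ m(\mathrm{d}t),\qquad\varphi\in C_c(G).
$$
On the product system $\bX\times\bW$ define the {\it observations}
$$
Y_r(\varphi):=r\,g_\varphi+W_r(\varphi),\qquad
\cY_r:=\sigma\bigl(Y_q(\varphi):q\leqslant r,\ \varphi\in C_c(G)\bigr),
$$
where the $\sigma$-algebras are completed. The pair $(x,Y_r)$ is a Markov process in the time $r$, in which the point $x\in E$ does not move. It commutes with the action, because $S_tg_\varphi=g_{\tau_t\varphi}$ and hence $S_tY_r(\varphi)=Y_r(\tau_t\varphi)$. Thus every $\cY_r$ is a factor, and the {\it filter}
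$$
\pi_r:=\Ee[\,\cdot\,|\,\cY_r]
$$
satisfies $\pi_rS_t=S_t\pi_r$ for all $r\geqslant0$ and $t\in G$.

The following lemma turns the defect of multiplicativity of the filter into a correlation with the white noise.

\begin{lem}\label{lem3.1}
There is an intertwiner $J_g$ from $\bW$ to $\bX$ such that, for all $\varphi\in C_c(G)$,
\begin{equation}\label{eq3.1}
\bigl\langle J_gW_1(\varphi),\,g_\varphi\bigr\rangle
=\int_0^1\Ee\bigl[\pi_r(g_\varphi^2)-(\pi_rg_\varphi)^2\bigr]\dd r
=\int_0^1\|g_\varphi-\pi_rg_\varphi\|_2^2\dd r .
\end{equation}
\end{lem}

\begin{proof}
The martingale $q\mapsto\pi_qg_\varphi$ is bounded in $L^2$ and is $L^2$-continuous outside a countable set, so it has a jointly measurable version. As in \cite{FKK72}, consider the innovation process
$$
I_r(\varphi):=Y_r(\varphi)-\int_0^r\pi_qg_\varphi\dd q
=W_r(\varphi)+\int_0^r(g_\varphi-\pi_qg_\varphi)\dd q .
$$
It has continuous paths, and the first expression shows that it is adapted to $(\cY_r)$. The increments of $W$ after time $r$ are independent of $\cY_r$, and $\pi_r(g_\varphi-\pi_qg_\varphi)=0$ for $q\geqslant r$. By the second expression, $I(\varphi)$ is therefore a $(\cY_r)$-martingale. It differs from $W(\varphi)$ by an absolutely continuous process, so the quadratic covariation of $I(\varphi)$ and $I(\varphi')$ at time $r$ is $r\int\varphi\varphi'\dd m$. By L\'evy's theorem, the families $(I_r(\varphi))_{r,\varphi}$ and $(W_r(\varphi))_{r,\varphi}$ have the same finite dimensional distributions.

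Consequently the substitution
$$
F\bigl(W_{r_1}(\varphi_1),\dots,W_{r_k}(\varphi_k)\bigr)\longmapsto F\bigl(I_{r_1}(\varphi_1),\dots,I_{r_k}(\varphi_k)\bigr)
$$
extends to a Markov isometry from $L^2(\bW)$ into $L^2(\bX\times\bW)$. Since $\pi_q$ commutes with $S_t$, we have $S_tI_r(\varphi)=I_r(\tau_t\varphi)$, so this isometry is an intertwiner. Let $J_g$ be its composition with the conditional expectation onto $L^2(\bX)$. As $W_1(\varphi)$ is centered and independent of $g_\varphi$,
$$
\langle J_gW_1(\varphi),g_\varphi\rangle=\Ee[I_1(\varphi)g_\varphi]
=\int_0^1\Ee[(g_\varphi-\pi_rg_\varphi)g_\varphi]\dd r .
$$
This is \eqref{eq3.1}, because $\pi_r$ is an orthogonal projection.
\end{proof}

Let $\cH(\bX)$ be the closed linear span of the functions $JW_1(\varphi)$, where $J$ is an intertwiner from $\bW$ to $\bX$ and $\varphi\in C_c(G)$. Our first theorem describes this space.

\begin{thm}\label{thm3.2}
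For every system $\bX$ we have $\cH(\bX)=L^2(\bX)\ominus L^2(\Pi)$.
\end{thm}

\begin{proof}
By (B2), $\Pi$ is independent of $\bW$ in every joining of $\bX$ and $\bW$. Hence $\cH(\bX)$ is orthogonal to $L^2(\Pi)$. Conversely, let $g$ be orthogonal to $\cH(\bX)$. We have to show that $g$ is $\Pi$-measurable.

The space $\cH(\bX)$ is invariant under all $S_t$, so every $g_\varphi$ is orthogonal to it. Thus the left hand side of \eqref{eq3.1} vanishes, and $g_\varphi$ is $\cY_r$-measurable for almost every $r\in(0,1)$. Since $\cY_r$ increases with $r$, this holds for every $r>0$. Letting $\varphi$ run through an approximate identity, we get
\begin{equation}\label{eq3.2}
g\mbox{ is }\cY_r\mbox{-measurable for every } r>0.
\end{equation}

Fix $c\in\R$ and $r,\delta>0$, and let $\cP:=\{[g>c],[g\leqslant c]\}$. For a compact set $K\subset G$ let $\cY_r^K$ be generated by the $Y_q(\varphi)$ with $q\leqslant r$ and $\varphi$ supported in $K$. By \eqref{eq3.2} and martingale convergence we can choose $K$ with $H(\cP\,|\,\cY^K_r)<\delta$. By invariance $H(\Phi_t^{-1}\cP\,|\,\cY_r^{tK})<\delta$ for all $t$. So, for every finite $F\subset G_0$,
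\begin{equation}\label{eq3.3}
H(\cP^F\,|\,\cY_r^{FK})\leqslant\delta|F| .
\end{equation}

We next bound the information carried by the observations. Choose countably many of the variables $Y_q(\varphi)$ which generate $\cY_r^{FK}$ up to null sets. Let $\bar\nu$ be their joint law, and let $\nu_x$ and $\nu_A$ be their conditional laws given $x\in E$ and given $A\in\cP^F$. Let $\nu$ be the law of the corresponding variables $W_q(\varphi)$. Given $x$, we observe the white noise translated by
$$
\zeta_x(t,q):=g(\Phi_tx)\,1_{FK}(t)\,1_{[0,r]}(q).
$$
The Cameron--Martin formula bounds the relative entropy: $\KL(\nu_x\|\nu)\leqslant\frac12\|\zeta_x\|^2$. Therefore
\begin{align*}
H(\cP^F)-H(\cP^F\,|\,\cY_r^{FK})
&=\sum_{A\in\cP^F}\mu(A)\KL(\nu_A\|\bar\nu)
\leqslant\sum_{A\in\cP^F}\mu(A)\KL(\nu_A\|\nu)\\
&\leqslant\int_E\KL(\nu_x\|\nu)\,\mu(\mathrm{d}x)
\leqslant\frac r2\,m(FK)\,\|g\|_2^2 .
\end{align*}
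The two sums differ by $\KL(\bar\nu\|\nu)\geqslant0$, and the next inequality is the convexity of the relative entropy. Taking $F=F_n$ and using \eqref{eq3.3} and \eqref{eq2.1}, we obtain $h(\cP)\leqslant\delta+\frac r2\|g\|_2^2$. As $r$ and $\delta$ are arbitrary, $h(\cP)=0$. Hence $[g>c]\in\Pi$ for every $c$.
\end{proof}

We recover a known form of relative disjointness (cf.\ \cite{GTW00}), which will be needed twice.

\begin{cor}\label{cor3.3}
An intertwiner $\Lambda$ from $\bX'$ to $\bX$ maps $L^2(\Pi(\bX'))$ into $L^2(\Pi(\bX))$, and it maps the orthogonal complement of the first space into that of the second.
\end{cor}

\begin{proof}
Products of intertwiners are intertwiners, so $\Lambda\cH(\bX')\subset\cH(\bX)$ and $\Lambda^*\cH(\bX)\subset\cH(\bX')$. Apply Theorem \ref{thm3.2}.
\end{proof}

\section{Quasi-similarity of systems with positive entropy}\label{sec4}

We come to the main result.

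\begin{thm}\label{thm4.1}
Let $\bX$ be a free ergodic system with $0<h(\bX)\leqslant\infty$, and let $\bZ$ be its Pinsker factor. Then there is an intertwiner from $\bZ\times\bW$ to $\bX$ which is injective, has dense range, and commutes with the multiplication by every function from $L^\infty(\Pi)$. In particular, $\bX\sim\bZ\times\bW$.
\end{thm}

The intertwiner will be found by a category argument. Let $\bX$ be as in the theorem and, with the notation of Lemma \ref{lem2.1}, put
$$
\cM:=\{\widetilde J:\ J\mbox{ is an intertwiner from $\bW$ to $\bX$ and } J=J\,\Ee_n\mbox{ for some } n\}.
$$
The set $\cM$ is nonempty, as one may take $Jf=\Ee f$. It is convex, since $J\mapsto\widetilde J$ is affine and $J=J\Ee_n$ implies $J=J\Ee_{n+1}$. Its closure $\overline\cM$ in the operator norm is a complete metric space. Every $M\in\overline\cM$ is an intertwiner, and both $M$ and $M^*$ commute with the multiplication by functions from $L^\infty(\Pi)$. We let $T$ act on $L^2(\bZ\times\bW)$ in the second variable. We shall see that $MT$ has the required properties for a generic $M\in\overline\cM$.

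The first perturbation lemma enlarges the range. Its proof is given in Appendix (A.3).

\begin{lem}\label{lem4.2}
Let $M\in\cM$ and $g=JW_1(\varphi)$, where $J$ is an intertwiner from $\bW$ to $\bX$ and $\varphi\in C_c(G)$. Then there are $M'\in\cM$ and $f\in L^2(\bZ\times\bW)$ such that $MTf=0$ and $M'Tf=g$.
\end{lem}

The second lemma does the same for the adjoint. A {\it local sign} is a Borel function $f$ on $\bW$, with values $\pm1$ and mean zero, which is measurable with respect to the noise in $K\times[0,n]$ for some compact $K$ and some $n$. The local signs and the constants span a dense subspace of $L^2(\bW)$. Indeed, on a nonatomic probability space, if $A$ and $A'$ are disjoint and have equal measure, then $1_A-1_{A'}$ is half the difference of two signs of mean zero. Such differences of indicators span a dense subspace of the functions of mean zero.

\begin{lem}\label{lem4.3}
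Let $M\in\cM$, let $f$ be a local sign, and let $\varepsilon>0$. Then there are $M'\in\cM$ and $v\in L^\infty(\bX)$ such that
$$
\|M'^*v-1\otimes f\|_2<\varepsilon\quad\mbox{and}\quad\|TM^*v\|_2<\varepsilon .
$$
\end{lem}

\begin{proof}
Let $U:=\{e\}$ if $G$ is countable. If $G=\R$, let $U:=[0,\kappa]$ with $\kappa>0$ small. In both cases we can arrange that
$$
f_U:=\frac1{m(U)}\int_US_tf\ m(\mathrm{d}t)\quad\mbox{satisfies}\quad\|f_U-f\|_2<\varepsilon .
$$
Choose a compact set $K\supset U$ and $n$ such that $f$ depends only on the noise in $K\times[0,n]$. Apply Lemma \ref{lem2.2} to $K$, with an entropy bound smaller than $h(\bX)/2$. This gives $\xi$ and $\bD$; let $\bXi$ be the system defined by $\xi$. Take also a Bernoulli system $\bC$ with $h(\bC)<h(\bX)/2$. By (B1) we may regard $\bC\times\bD$ as a factor of $\bX$, and by (B2) this factor is independent of $\Pi$.

Since $K\supset U$, the set $\xi\cap U$ has at most one point. Let $1/b>0$ be the probability that it has one, and define a function on $\bD$ by
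$$
u(\sigma):=b\sum_{t\in U}\sigma(t).
$$

\medskip
{\it Step 1: sampling the noise.}
To a point $(\xi,\omega)$ of $\bXi\times\bW$ assign the configuration $t\mapsto1_\xi(t)f(\Phi_t\omega)$. This map is equivariant. The variable $S_tf$ depends only on the noise in $tK\times[0,n]$, and these sets are disjoint for $t\in\xi$. So, given $\xi$, the signs are independent and fair, and we have a factor map onto $\bD$. Let $Q:L^2(\bD)\to L^2(\bW)$ be the composition with this map, followed by integration over $\xi$. Then $Q$ is an intertwiner and $\Ee_nQ=Q$. The intensity of $\xi$ is $1/(b\,m(U))$, hence
\begin{equation}\label{eq4.1}
Qu=b\ \Ee_\xi\sum_{t\in\xi\cap U}S_tf=f_U .
\end{equation}

\medskip
{\it Step 2: many copies of $\bD$ in $\bX$.}
Let $\eta$ be a Borel function on $\bC$ with values $\pm1$. To a point $(y,\sigma)$ of $\bC\times\bD$ assign the configuration $t\mapsto\eta(\Phi_ty)\sigma(t)$. This map is equivariant. Given $y$ and the support of $\sigma$, the new signs are again independent and fair. So we have a factor map onto $\bD$, and it induces an isometric intertwiner $V_\eta$ from $\bD$ to $\bX$. Put
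$$
J_\eta:=V_\eta Q^*,\qquad M_\eta:=\widetilde{J_\eta},\qquad v_\eta:=V_\eta u .
$$
Since $Q^*=Q^*\Ee_n$, we have $M_\eta\in\cM$. Let $a\in L^\infty(\Pi)$ and $f'\in L^2(\bW)$. The independence of $\Pi$ and $\bC\times\bD$ gives
$$
\langle v_\eta,M_\eta(a\otimes f')\rangle=\int a\,(V_\eta u)(V_\eta Q^*f')\dd\mu=\Bigl(\int a\dd\mu\Bigr)\langle Qu,f'\rangle .
$$
By \eqref{eq4.1}, $M_\eta^*v_\eta=1\otimes f_U$. Thus the first required inequality holds for $M'=M_\eta$ and $v=v_\eta$, whatever $\eta$ is.

\medskip
{\it Step 3: the choice of $\eta$.}
We claim that
\begin{equation}\label{eq4.2}
\|TM^*v\|_2\leqslant\|v\|_{3/2}\quad\mbox{for every } v\in L^\infty(\bX)\mbox{ independent of }\Pi .
\end{equation}
Since $M$ fixes the $\Pi$-measurable functions, $M^*$ preserves conditional expectations given $\Pi$. Hence
$$
\Ee\bigl[|M^*v|^{3/2}\,\big|\,\Pi\bigr]\leqslant\Ee\bigl[M^*(|v|^{3/2})\,\big|\,\Pi\bigr]
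=\Ee\bigl[|v|^{3/2}\,\big|\,\Pi\bigr]=\|v\|_{3/2}^{3/2}.
$$
In other words, $\|(M^*v)(z,\cdot)\|_{3/2}\leqslant\|v\|_{3/2}$ for almost every point $z$ of $\bZ$. Applying \eqref{eq2.2} for each such $z$ and integrating the squares, we get \eqref{eq4.2}.

Now split the nonatomic space of $\bC$ into Borel sets $A_1,\dots,A_k$ of measure $1/k$, and put
$$
u_i(y,\sigma):=b\sum_{t\in U}1_{A_i}(\Phi_ty)\,\sigma(t).
$$
The function $|u_i|$ equals $b$ with probability $1/(bk)$ and vanishes otherwise. If $\eta=\sum_i\epsilon_i1_{A_i}$ with $\epsilon_i=\pm1$, then $v_\eta=\sum_i\epsilon_iu_i$. Averaging over the $2^k$ choices of signs and using \eqref{eq4.2},
$$
2^{-k}\sum_{\epsilon}\|TM^*v_\eta\|_2^2=\sum_{i=1}^k\|TM^*u_i\|_2^2\leqslant k\,b^2(bk)^{-4/3}=b^{2/3}k^{-1/3}.
$$
The number $b$ does not depend on $k$. So, for large $k$, some choice of signs gives $\|TM^*v_\eta\|_2<\varepsilon$.
\end{proof}

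\begin{proof}[Proof of Theorem \ref{thm4.1}]
For $g\in L^2(\bX)$, $g'\in L^2(\bZ\times\bW)$, and $\delta>0$, the sets
\begin{align*}
O(g,\delta)&:=\{M\in\overline\cM:\ \dist(g,\ran MT)<\delta\},\\
O^*(g',\delta)&:=\{M\in\overline\cM:\ \dist(Tg',\ran TM^*)<\delta\}
\end{align*}
are open in $\overline\cM$. They are equal to $\overline\cM$ when $g$, respectively $g'$, belongs to $L^\infty(\Pi)$. For $M,M'\in\cM$ and $0<\theta<1$ write $M_\theta:=(1-\theta)M+\theta M'$. Then $M_\theta\in\cM$ and $\|M_\theta-M\|\leqslant2\theta$.

Let $g=JW_1(\varphi)$ and $M\in\cM$. With $M'$ and $f$ from Lemma \ref{lem4.2} we have $M_\theta T(f/\theta)=g$ for every $\theta$. Hence $O(g,\delta)$ is dense.

Let $g'=a\otimes f$, where $a\in L^\infty(\Pi)$ and $f$ is a local sign. Given $M\in\cM$ and $\theta$, choose $\varepsilon>0$ with $\|a\|_\infty\varepsilon/\theta<\delta$, and take $M'$ and $v$ from Lemma \ref{lem4.3}. Then
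$$
TM_\theta^*(av/\theta)-Tg'=a\,T(M'^*v-1\otimes f)+\frac{1-\theta}\theta\,a\,TM^*v
$$
has norm at most $\|a\|_\infty\varepsilon/\theta<\delta$. Hence $O^*(g',\delta)$ is dense too.

By Theorem \ref{thm3.2}, the functions $g$ considered above, together with $L^\infty(\Pi)$, span a dense subspace of $L^2(\bX)$. The functions $g'$, together with $L^\infty(\Pi)$, span a dense subspace of $L^2(\bZ\times\bW)$. So do their images under $T$, because $T$ has dense range. By separability, countably many $g$ and $g'$ suffice. Baire's theorem gives an $M\in\overline\cM$ which lies in all the corresponding sets $O(g,1/j)$ and $O^*(g',1/j)$, $j\geqslant1$. Then $MT$ and its adjoint $TM^*$ have dense ranges, and $MT$ is the required intertwiner.
\end{proof}

\subsection{Pinsker factors and Kolmogorov systems}\label{subsec4.1}

Theorem \ref{thm4.1} reduces the quasi-similarity problem to the case of zero entropy.

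\begin{cor}\label{cor4.4}
Two free ergodic systems of positive entropy are quasi-similar if and only if their Pinsker factors are quasi-similar.
\end{cor}

\begin{proof}
Let $\bZ$ and $\bZ'$ be the Pinsker factors of $\bX$ and $\bX'$. If $\bZ\sim\bZ'$, then tensoring the intertwiner with the identity gives $\bZ\times\bW\sim\bZ'\times\bW$, and Theorem \ref{thm4.1} yields $\bX\sim\bX'$.

Conversely, let $\Lambda$ be an injective intertwiner from $\bX'$ to $\bX$ with dense range. By Corollary \ref{cor3.3} it is the direct sum of an intertwiner from $\bZ'$ to $\bZ$ and an operator between the orthogonal complements. Each summand is injective and has dense range.
\end{proof}

\begin{cor}\label{cor4.5}
A free system is quasi-similar to a Bernoulli system if and only if it is a $K$-system. In particular, the $K$-automorphisms form a single quasi-similarity class, and so do the $K$-flows.
\end{cor}

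\begin{proof}
By Theorem \ref{thm4.1} every free $K$-system is quasi-similar to $\bW$. Conversely, a Bernoulli system is a $K$-system by (B2). A system which is quasi-similar to a $K$-system is nontrivial, and by Corollary \ref{cor3.3} its Pinsker factor is trivial.
\end{proof}

\begin{rem}
$(i)$ In \cite{FrLe10} quasi-similarity means the existence of an intertwiner with dense range in each direction, which is formally weaker than our definition. The proofs of Corollaries \ref{cor4.4} and \ref{cor4.5} apply to that notion as well.

$(ii)$ In Corollary \ref{cor4.5} one cannot ask for an intertwiner with bounded inverse, because such an operator preserves entropy. Indeed, let $\bX$ and $\bX'$ be ergodic and let an intertwiner $\Lambda$ from $\bX'$ to $\bX$ be onto, so that $\|\Lambda^*v\|_2\geqslant c\|v\|_2$ for some $c>0$. Let $(\lambda_{x'})$ be the disintegration of the associated joining over $\bX'$. Then $\int\sum_{A\in\cP}\lambda_{x'}(A)^2\,\mu'(\mathrm{d}x')\geqslant c^2$ for every finite partition $\cP$ of $E$. Refining $\cP$, we see that $\lambda_{x'}$ has atoms with positive probability. Condition the joining on the invariant event that $x$ is an atom of maximal mass of $\lambda_{x'}$. By ergodicity the result is again a joining, and it is a finite extension of $\bX'$. Hence $h(\bX)\leqslant h(\bX')$.
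\end{rem}

\subsection{Non-Bernoulli actions in the Bernoulli class}\label{subsec4.2}

Ornstein \cite{Or73a} constructed a $K$-automorphism which is not Bernoulli. So Corollary \ref{cor4.5} answers the question of \cite{RyTh24} for $G=\Z$. The answer passes to larger groups, amenable or not. The definitions of systems, intertwiners, and Bernoulli systems remain unchanged.

\begin{cor}\label{cor4.7}
Every countable group $G$ with an element $\gamma$ of infinite order has an action which is quasi-similar to a Bernoulli action, but is not a factor of any Bernoulli action.
\end{cor}

\begin{proof}
For an automorphism $\Psi$ of $(E,\mu)$, the co-induced action of $G$ is defined on
$$
\{x:G\to E:\ x(t\gamma)=\Psi x(t)\mbox{ for all } t\in G\}
$$
by $(\Phi_ux)(t):=x(ut)$. The values of $x$ on a set of representatives of $G/\langle\gamma\rangle$ are taken independent with law $\mu$. Each $\Phi_u$ permutes these coordinates and applies powers of $\Psi$ to them. The action co-induced from a Bernoulli automorphism is Bernoulli.

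Let $\Psi$ be a non-Bernoulli $K$-automorphism. By Corollary \ref{cor4.5} there is an injective intertwiner $\Lambda$, with dense range, from a Bernoulli automorphism to $\Psi$. The tensor power of $\Lambda$ over $G/\langle\gamma\rangle$ is an intertwiner between the co-induced actions. Products of functions of finitely many coordinates span dense subspaces, so this tensor power and its adjoint have dense ranges.

Finally, $x\mapsto x(e)$ is a factor map from $\Phi_\gamma$ onto $\Psi$. The restriction of a Bernoulli action to $\langle\gamma\rangle$ is a Bernoulli automorphism. If the action co-induced from $\Psi$ were a factor of a Bernoulli action, then $\Psi$ would be Bernoulli by (B3), a contradiction.
\end{proof}

\begin{rem}
We do not settle the existence question for infinite torsion groups. For the amenable ones, Corollary \ref{cor4.5} shows that a free non-Bernoulli member of the Bernoulli class is the same thing as a free non-Bernoulli $K$-system.
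\end{rem}

\section{A Markov process common to all Kolmogorov flows}\label{sec5}

In this section $G=\R$, written additively. Following Misra, Prigogine, and Courbage \cite{MPC79}, call a nontrivial flow $\bX$ {\it intrinsically random} if there are a standard probability space $(E',\mu')$, a semigroup $(P_t)_{t\geqslant0}$ of Markov operators on $L^2(E',\mu')$, and an injective Markov operator $\Lambda:L^2(\bX)\to L^2(E',\mu')$ with dense range, such that
\begin{equation}\label{eq5.1}
P_t\Lambda=\Lambda S_t\ \mbox{ for } t\geqslant0,\qquad
\lim_{t\to\infty}\Bigl\|P_tf-\int f\dd\mu'\Bigr\|_2=0\ \mbox{ for } f\in L^2(E',\mu').
\end{equation}
Goldstein, Misra, and Courbage \cite{GMC81} showed that $K$-flows are intrinsically random, with a semigroup built from the given flow. We show that one semigroup serves for all of them.

\paragraph{Example: an Ornstein--Uhlenbeck process driven by the shift.}
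Let $w(u):=1/(1+e^u)$; the use of such a decreasing weight comes from \cite{MPC79}. For $t\geqslant0$ put $w_t(u):=w(u+t)/w(u)\in(0,1]$. We regard $w$ and $w_t$ as multiplication operators on $L^2(\R\times\R_+)$, and define on $L^2(\bW)$
$$
P^\circ_t:=S_t\,\Gamma(w_t)=\Gamma(\tau_tw_t),\qquad t\geqslant0 .
$$
Since $\tau_tw_t\zeta(u,r)=\frac{w(u)}{w(u-t)}\zeta(u-t,r)$, these operators form a Markov semigroup. Like the transition functions in \cite{BBC24}, it is the product of a flow with Markov operators. Here these are Ornstein--Uhlenbeck operators whose rate depends on the site $u$, so the two factors do not commute.

\begin{thm}\label{thm5.1}
For a nontrivial flow $\bX$ the following statements are equivalent.
\begin{enumerate}
\item[(i)] $\bX$ is a $K$-flow.
\item[(ii)] $\bX$ is intrinsically random, with the semigroup $(P_t^\circ)_{t\geqslant0}$.
\item[(iii)] $\bX$ is intrinsically random.
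\end{enumerate}
\end{thm}

The new part is $(i)\rightarrow(ii)$. The implication $(iii)\rightarrow(i)$ is a short disjointness argument, included for completeness.

\begin{proof}
$(i)\rightarrow(ii)$. By Theorem \ref{thm4.1} there is an injective intertwiner $\Lambda_0$ from $\bX$ to $\bW$ with dense range. The Markov operator $\Gamma(w)$ is self-adjoint, and it is injective because $w>0$. So $\Lambda:=\Gamma(w)\Lambda_0$ is injective with dense range. The operator identity $\tau_tw_tw=w\tau_t$ gives $P_t^\circ\Lambda=\Lambda S_t$. As $t\to\infty$ we have $w_t\to0$ pointwise, hence $\tau_tw_t\to0$ strongly. Therefore $P_t^\circ\to0$ strongly on every Wiener chaos of positive order, and \eqref{eq5.1} follows.

The implication $(ii)\rightarrow(iii)$ is trivial.

$(iii)\rightarrow(i)$. Let $(y_n)_{n\in\Z}$ be the stationary Markov chain with law $\mu'$ and transition operator $P_1$, and let $\cF_n:=\sigma(y_k:k\leqslant n)$. If $F$ is a bounded function of $y_{-k},\dots,y_k$ and $\Ee[F\,|\,\cF_{-k}]=F_0(y_{-k})$, then for $n\geqslant k$
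$$
\Ee[F\,|\,\cF_{-n}]=(P_{n-k}F_0)(y_{-n}),
$$
which tends to $\Ee F$ in $L^2$ by \eqref{eq5.1}. So $\bigcap_n\cF_n$ is trivial. By the Rokhlin--Sinai theorem \cite{RoSi61}, the shift of the chain has trivial Pinsker factor.

For $f\in L^2(\bX)$, the first relation in \eqref{eq5.1} shows that $(\Lambda S_{-n}f)(y_n)$ is an $L^2$-bounded $(\cF_n)$-martingale. Let $\widehat\Lambda f$ be its limit as $n\to\infty$. Then $\widehat\Lambda$ is a Markov operator which intertwines $S_1$ with the shift of the chain. If $f\in L^2(\Pi)$ has mean zero, then $\widehat\Lambda f=0$ by Corollary \ref{cor3.3}, applied to the group $\Z$. Hence $(\Lambda f)(y_0)=\Ee[\widehat\Lambda f\,|\,\cF_0]=0$, and $f=0$ because $\Lambda$ is injective. Thus $\Pi$ is trivial.
\end{proof}

\section*{Appendix}

\begin{proof}[(A.1) Proof of Lemma \ref{lem2.1}]
Let $\lambda$ be the joining of $\bX$ and $\bW$ for which $Jf=\Ee_\lambda[f\,|\,\bX]$. By (B2), $\Pi$ and $\bW$ are independent under $\lambda$, so they generate a copy of $\bZ\times\bW$. Let $\widetilde J$ be the restriction of $\Ee_\lambda[\,\cdot\,|\,\bX]$ to the $L^2$-space of this factor. It is an intertwiner, and $\widetilde J(a\otimes f)=a\,Jf$ because $a$ is a function on $\bX$. Uniqueness holds since the products $a\otimes f$ span a dense subspace.
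\end{proof}

\begin{proof}[(A.2) Proof of Lemma \ref{lem2.2}]
Let first $G$ be countable. Take independent symbols $0,1,-1$ at the sites of $G$, with probabilities $1-p$, $p/2$, $p/2$. For small $p>0$ this Bernoulli system has entropy less than $\varepsilon$. Replace the symbol at $t$ by $0$ whenever another site of the finite set $tKK^{-1}$ carries a nonzero symbol in the original family. This operation is equivariant. The support $\xi$ of the resulting configuration has positive intensity and satisfies $(i)$. The operation depends only on the positions of the nonzero symbols, so given $\xi$ the remaining signs are independent and fair. This proves $(ii)$.

Let now $G=\R$ and $L>\operatorname{diam}K$. Let $\xi$ be the stationary renewal set whose gaps equal $L$ or $\sqrt2L$, each with probability $\frac12$. It satisfies $(i)$, and its flow $\bXi$ is Bernoulli by (B3). Placing at each $t\in\xi$ the sign of $W(1_{[t,t+L]\times[0,1]})$ realizes $\bD$ as a factor of $\bXi\times\bW$. So $\bD$ is Bernoulli, again by (B3). It is a special flow over the uniform shift on four symbols, under a roof which is at least $L$. By Abramov's formula $h(\bD)\leqslant(\log4)/L$, which is less than $\varepsilon$ for large $L$.
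\end{proof}

\begin{proof}[(A.3) Proof of Lemma \ref{lem4.2}]
Write $M=\widetilde{J_0}$ with $J_0=J_0\Ee_n$. Define a contraction $A$ of $L^2(G\times\R_+)$ by
$$
A\zeta(u,r):=\zeta(u,r+n)\,1_{[0,1]}(r).
$$
It commutes with every $\tau_t$, so $\Gamma(A)$ is an intertwiner, and $\Gamma(A)=\Gamma(A)\Ee_{n+1}$. Hence $J_1:=J\,\Gamma(A)$ defines an element $M':=\widetilde{J_1}$ of $\cM$. The function $f_0:=W_{n+1}(\varphi)-W_n(\varphi)$ satisfies
$$
Tf_0=\rho f_0,\qquad\Ee_nf_0=0,\qquad\Gamma(A)f_0=W_1(\varphi).
$$
Therefore $f:=\rho^{-1}(1\otimes f_0)$ satisfies $MTf=J_0f_0=0$ and $M'Tf=J_1f_0=g$.
\end{proof}

\end{document}
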